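# The natural parametrization of SLE is its d-variation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let γ be chordal SLE$_\kappa$ in capacity time, with κ ≠ 8 and $d=\min(1+\kappa/8,2)$. We prove that $\sum_j|\gamma(t_j)-\gamma(t_{j-1})|^d$ converges to a positive constant times the natural parametrization along every sequence of deterministic partitions with mesh tending to zero. The rate in $L^1$ is polynomial, and convergence is almost surely valid under a logarithmic condition on the mesh. We also determine exactly which of the derivative sums proposed by Lawler and Sheffield converge, and compute their limits. This settles two conjectures from their paper. The variation theorem fails at κ = 8.

## 1. Introduction

Fix κ > 0 and put $a=2/\kappa$ and $d=\min(1+\kappa/8,2)$. Let $U$ be a standard Brownian motion with filtration $(\mathcal F_t)$, and let
$$\partial_tg_t(z)=\frac a{g_t(z)-U_t},\qquad g_0(z)=z,\qquad f_t(z)=g_t^{-1}(z+U_t).$$
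Each $f_t$ extends continuously to $\overline{\mathbb H}$, and $\gamma(t)=f_t(0)$ is the SLE$_\kappa$ curve [RS, LSW]. For κ < 8, let $\Theta_t$ be the natural parametrization, normalized as in [LS]. For κ ≥ 8, let $\Theta_t$ be the area of $\gamma[0,t]$. We write $\Theta([s,t])=\Theta_t-\Theta_s$.

### Previous results

Lawler and Sheffield [LS] constructed Θ for κ < 5.021… as the almost sure limit, along $n=2^k$, of a localized version of the sums
$$\sum_{1\le j\le nt}n^{-d/2}\int_{\mathbb H}|f'_{j/n}(z/\sqrt n)|^d\,\nu(dz).\tag{1}$$
They used one particular measure ν, for which the summands are conditional expectations of increments of Θ. In [LS, §2.2] they conjectured that Θ is also given, up to constants, by:

1. the Minkowski content;
2. the $d$-variation $\lim\sum_j|\gamma(t_j)-\gamma(t_{j-1})|^d$, for a wide class of partitions (see also [K, L]);
3. the limit of (1) for a general finite measure ν, such as $\nu=\delta_i$.

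Lawler and Zhou [LZ] constructed Θ for all κ < 8. Lawler and Rezaei proved $L^1$ convergence of the Lawler–Sheffield approximations for all κ < 8 [LR1], and proved the first conjecture [LR2]. All moments of Θ are finite [RZ], and sharp exponential integrability is known [Z2]. An exact Hausdorff gauge was recently found [O], and the resulting measure was identified with Θ [Z1].

The known results on variation concern the supremum over all partitions. The $p$-variation is finite for $p>d$ [FT], and the optimal variation gauge is $x^d(\log\log(1/x))^{1-d}$ [HY]. In particular, the supremum of the $d$-variation sums is infinite. To my knowledge, the second and third conjectures have remained open.

### New results

A partition $\pi=\{0=t_0<\dots<t_k=1\}$ is always deterministic, and $|\pi|$ is its mesh. Other time horizons follow by scaling.

**Theorem A.** *Let κ ≠ 8. There are $c_\kappa,C,\alpha\in(0,\infty)$, depending only on κ, such that for every partition π,*
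$$\mathbf E\sup_{t\le1}\Big|\sum_{0<t_j\le t}|\gamma(t_j)-\gamma(t_{j-1})|^d-c_\kappa\Theta_t\Big|\le C|\pi|^\alpha .$$
*Along any sequence of partitions with $|\pi_k|\le(\log k)^{-1/\alpha}$ for large $k$, the supremum is almost surely $O(|\pi_k|^\alpha)$.*

The partitions need not be nested or regular. For example, the sums with $t_j=j/n$ converge almost surely as $n\to\infty$ through all integers.

For $z=x+iy\in\mathbb H$ with argument θ, put
$$q=|2a-\tfrac12|,\qquad r=\min(1,4a),\qquad \mathfrak c=a\int_0^\pi\sin^{2q-1}\theta\,d\theta,$$
$$H(z)=y^{2-d}\sin^{-r}\theta,\qquad \varrho(z)=\frac{1+|z|^2}{y}\ge2 .$$

**Theorem B.** *Let κ ≠ 8, let ν be a finite measure on $\mathbb H$, and with $h_j=t_j-t_{j-1}$ set*
$$S^{\pi,\nu}_t=\sum_{0<t_j\le t}h_j^{d/2}\int|f_{t_j}'(\sqrt{h_j}\,z)|^d\,\nu(dz).$$

1. *If $\int H\,d\nu<\infty$, then $\mathbf E\sup_{t\le1}\big|S_t^{\pi,\nu}-\mathfrak c^{-1}\Theta_t\int H\,d\nu\big|\to0$ as $|\pi|\to0$.*
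2. *If $\int H\varrho^\epsilon d\nu<\infty$ for some $\epsilon>0$, the rate is polynomial, so convergence is almost sure along dyadic partitions. If ν has compact support in $\mathbb H$, both error bounds of Theorem A hold.*
3. *If $\int H\,d\nu=\infty$, then $S_t^{\pi,\nu}\to\infty$ in probability for every $t\in(0,1]$.*

Thus the third conjecture holds exactly when $\int H\,d\nu<\infty$.

Both theorems follow from a universality statement. For $R\ge2$, let $K_R=\{0\}\cup\{z\in\mathbb H:\varrho(z)\le R\}$. For $I=[s,s+h]$, define
$$\Gamma_I(v,z)=f_{s+vh}(\sqrt h\,z),\qquad (v,z)\in[0,1]\times K_R .$$
A *size functional* is a map $\Phi:C([0,1]\times K_R;\mathbb C)\to[0,\infty)$ that is Lipschitz for the supremum norm and satisfies $\Phi(\lambda\Gamma+w)=|\lambda|\Phi(\Gamma)$ for all $\lambda,w\in\mathbb C$. For example, $\Phi(\Gamma_I)$ can be the distance between the endpoints of $\gamma|_I$, or the diameter of $\gamma(I)$.

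**Theorem C.** *Let κ ≠ 8. There are $C,\alpha>0$, depending only on κ, with the following property. For every size functional Φ, with $F_I=\Phi(\Gamma_I)^d$, the limit*
$$c_\Phi=\lim_{t\to\infty}\frac{\mathbf EF_{[t,t+1]}}{\mathbf E\Theta([t,t+1])}\in[0,\infty)\tag{2}$$
*exists, and for every partition π, viewed as a set of intervals,*
$$\mathbf E\sup_{t\le1}\Big|\sum_{I\in\pi,\ I\subset[0,t]}F_I-c_\Phi\Theta_t\Big|\le \operatorname{Lip}(\Phi)^dR^C|\pi|^\alpha .$$
*The almost sure assertion of Theorem A also holds.*

**Proposition D.** *For κ = 8, $\sum_{j=1}^n|\gamma(j/n)-\gamma((j-1)/n)|^2\to0$ in $L^1$.*

We do not evaluate $c_\kappa$ beyond (2), optimize α, or treat partitions chosen from the curve.

**Method.** Conditionally on the past at a sufficiently earlier time, $F_I$ and $\Theta(I)$ are approximately averages of the same random function along a weighted reverse Loewner flow. This flow forgets its starting point, so the two conditional means are nearly proportional. A martingale law of large numbers finishes the proof.

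The reverse-flow martingale and its time change come from [RS, L, LS]. The chaining in §4 follows [RS], and §6 is in the spirit of McLeish's mixingale method [M].

## 2. Preliminaries

Until §8 we assume κ ≠ 8, so $q>0$. The positive constants $C,c,\beta$ depend only on κ and may change from line to line. We fix the notation
$$b(t)=t^{d/2-1},\qquad\delta=\frac q{4(q+1)},\qquad p=\min(q,1),$$
$$u_t(z)=\frac{|f_t'(z)|^d}{H(z)},\qquad D_t=u_t(i)=|f_t'(i)|^d.$$
For $s\le t$, the map $f_{s,t}=f_s^{-1}\circ f_t$ is generated by $U_{s+\cdot}-U_s$. It is independent of $\mathcal F_s$.

### 2.1 Distortion

For $f$ univalent on $\mathbb H$, Koebe's theorems give
$$\varrho(z)^{-C}\le|f'(z)/f'(i)|\le\varrho(z)^C,\qquad|f(z)-f(i)|\le\varrho(z)^C|f'(i)|,\tag{K1}$$
$$|f'(w)/f'(z)-1|\le C|w-z|/\operatorname{Im}z\quad\text{if }|w-z|\le\tfrac12\operatorname{Im}z,\tag{K2}$$
$$|f(w)-f(z)|\ge\tfrac14|f'(z)|\min(|w-z|,\operatorname{Im}z).\tag{K3}$$
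For our maps, (K3) extends to real $w$ by continuity.

For fixed $t$, the reverse flow $Z_v=X_v+iY_v=f_{t-v,t}(z)$ satisfies
$$dZ_v=-\frac a{Z_v}\,dv+dB_v,\qquad B_v=U_t-U_{t-v}.$$
The drift of $X$ points towards zero, and $0\le\partial_vY_v^2\le2a$. Hence
$$y\le Y_v\le\sqrt{y^2+2av},\qquad|X_v|\le|x|+\operatorname{osc}_{[t-v,t]}U.\tag{3}$$
Put $\omega(t,h)=2+h^{-1/2}\operatorname{osc}_{[t,t+h]}U$. This variable has Gaussian tails and is independent of $\mathcal F_t$. By (3) and (K1), for $0\le v\le h$ and $\sqrt h/2\le y\le\sqrt h$,
$$|f_{t+v}(iy)-f_t(i\sqrt h)|\le\omega(t,h)^C\sqrt h\,|f_t'(i\sqrt h)|.\tag{4}$$

### 2.2 An auxiliary diffusion

Let $J$ be the diffusion with generator $\mathcal A=\frac12\partial_j^2-q\tanh j\,\partial_j$. Its invariant density is proportional to $\cosh^{-2q}j$. For $\psi(j)=\cosh^qj$ and $\chi(j)=1-e^{-j}$,
$$\mathcal A\psi=\Big(-\frac{q^2}2+\frac{q(q+1)}2\operatorname{sech}^2j\Big)\psi,\qquad\mathcal A\chi\le-\tfrac12e^{-j}\quad(j\ge0).\tag{5}$$
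In particular, $\mathcal A\psi\le-\frac{q^2}4\psi+C\mathbf 1_{\{|j|\le C\}}$. Dynkin's formula and the supermartingale maximal inequality give, for all $\sigma\ge0$,
$$\mathbf E_j\psi(J_\sigma)\le C\psi(j),\qquad\mathbf P_j\Big(\sup_{[\sigma,\sigma+1]}\cosh J>x\Big)\le C\psi(j)x^{-q}.\tag{6}$$
For a large constant $k$, we have $\mathcal A(\psi+k\chi)\le-c(\psi+k\chi)$ on $(0,\infty)$. By symmetry, for every $j$,
$$\mathbf P_j(J\text{ has no zero in }[0,\sigma])\le C\psi(j)e^{-c\sigma}.\tag{7}$$

### 2.3 Known properties of Θ

Define $G(z)=y^{d-2}\sin^{2q-1+r}\theta$ and
$$\phi_t(z)=\mathbf P_j\Big(y^2\int_0^\infty e^{-2a\sigma}\cosh^2J_\sigma\,d\sigma\le t\Big),\qquad\sinh j=x/y.$$
The process Θ is continuous, and $\Theta_t=\mu_t(\mathbb H)$ for an increasing adapted family of measures $\mu_t$ with the following properties.

- **(N1)** Replacing $U_t$ by $\lambda U_{t/\lambda^2}$ replaces $\Theta_t$ by $\lambda^d\Theta_{t/\lambda^2}$.
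- **(N2)** $\mu_{s+t}-\mu_s$ is the image under $f_s$ of $|f_s'|^d\mu^s_t$, where $\mu^s$ is constructed from $U_{s+\cdot}-U_s$.
- **(N3)** $\mathbf E\mu_t(dz)=G(z)\phi_t(z)\,dA(z)$, where $dA$ is area.
- **(N4)** $0<\mathbf E\Theta_1^2<\infty$.

For κ < 8, (N1)–(N3) are the standard scaling, covariance and expectation formulas [LS, LZ, LR1, LR2]. The representation of $\phi_t$ is in [LS, §3.3]. By [RZ, Theorem 1.2], the natural length in the unit half-disc has all moments. Scaling and the Gaussian tail of $\sup_{t\le1}|\gamma(t)|$ then give (N4).

For κ > 8, we have $G=1$, and $\mu_t$ is area on the hull. Only (N3) needs comment. Change time so that $\operatorname{Im}g_t(z)=ye^{-a\sigma}$, and put $\sinh J=\cot\arg(g_t(z)-U_t)$. By Itô's formula, $J$ has generator $\mathcal A$, and $dt=y^2e^{-2a\sigma}\cosh^2J\,d\sigma$. So $\phi_t(z)$ is the probability that $z$ is swallowed by time $t$.

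By (N1), $\mathbf E\Theta_t=t^{d/2}\mathbf E\Theta_1$. Scaling and Blumenthal's law give $\Theta_t>0$ almost surely for $t>0$. With $m=HG\,dA=\sin^{2q-1}\theta\,dA$, properties (N2) and (N3) give
$$\mathbf E[\Theta_{s+t}-\Theta_s\mid\mathcal F_s]=\int u_s\,\phi_t\,dm.\tag{8}$$

**Lemma 1.** *We have $\int\phi_t\,dm=\mathfrak ct$. For $t\ge1$, also $\int\varrho^p\phi_t\,dm\le Ct^2$.*

*Proof.* Since $\phi_t(z)=\phi_1(z/\sqrt t)$, it suffices to take $t=1$. We have
$$y^2\int_0^1e^{-2a\sigma}\cosh^2J_\sigma\,d\sigma\ge c|z|^2\exp\Big(-2\sup_{\sigma\le1}|J_\sigma-J_0|\Big).$$
The drift of $J$ is bounded, so $\phi_1(z)$ decays faster than any power of $|z|$. As $p<\min(2q,2)$, integration in polar coordinates gives the second claim.

For the first, let $J$ be stationary. Under $\sinh J_0=\cot\theta$, the density of θ is proportional to $\sin^{2q-1}\theta$. The process
$$\xi_\sigma=\int_0^\infty e^{-2av}\cosh^2J_{\sigma+v}\,dv$$
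is stationary, and is finite by (6). Integrating first in $|z|$ gives
$$\int\phi_1\,dm=\frac12\,\mathbf E\Big[\frac{\cosh^2J_0}{\xi_0}\Big]\int_0^\pi\sin^{2q-1}\theta\,d\theta.$$
Now $\cosh^2J_\sigma/\xi_\sigma=2a-\partial_\sigma\log\xi_\sigma$. By stationarity of ξ, the time averages of this process tend to $2a$ in probability. By the ergodic theorem, its mean is $2a$. ∎

## 3. The weighted reverse flow

Write $Z_v'=|\partial_zZ_v|$. The Loewner equation gives
$$\frac{Z_v'}{Y_v}=\frac1y\exp\Big(-2a\int_0^v\frac{Y_w^2}{|Z_w|^4}\,dw\Big).\tag{9}$$
Let $N_v=(Z_v')^dH(Z_v)/H(z)$. By Itô's formula, the drift of $dN/N$ is
$$|Z|^{-4}\big[(r-1)(\tfrac r2-2a)X^2+(\tfrac r2-2a(d-1))Y^2\big].$$
This vanishes, because $r\in\{1,4a\}$ and $d=1+r/(4a)$. Thus $dN=rX|Z|^{-2}N\,dB$. Since $|X|/|Z|^2\le1/y$, the process $N$ is a martingale.

Weighting by $N$ gives the law $\mathbf P_z^*$ of the diffusion
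$$dX=\frac{(r-a)X}{|Z|^2}\,dv+dW,\qquad dY=\frac{aY}{|Z|^2}\,dv,\tag{10}$$
where $W$ is a Brownian motion. This diffusion obeys Brownian scaling. Let $P_v$ be its semigroup. By the chain rule and independence, for Borel $g\ge0$,
$$\mathbf E\big[u_t(z)\,g(f_{s,t}(z),|f_{s,t}'(z)|)\mid\mathcal F_s\big]=\mathbf E_z^*\big[u_s(Z_{t-s})\,g(Z_{t-s},Z'_{t-s})\big],\tag{11}$$
where $u_s$ is held fixed on the right. In particular,
$$\mathbf E[u_t(z)\mid\mathcal F_s]=P_{t-s}u_s(z),\qquad\mathbf Eu_t(z)=\mathbf E_z^*[1/H(Z_t)].$$

In the time $\sigma=a^{-1}\log Y$, Itô's formula turns (10) into
$$Z=e^{a\sigma}(\sinh J_\sigma+i),\qquad dv=e^{2a\sigma}\cosh^2J_\sigma\,d\sigma.\tag{12}$$
Here $J$ has drift $(r-2a-\frac12)\tanh J=-q\tanh J$. So it is the diffusion of §2.2, started at time $a^{-1}\log y$.

**Lemma 2.** *For $t,x\ge1$,*
$$\mathbf P_i^*\big(\varrho(Z_t/\sqrt t)>x\ \text{ or }\ Z_t'>x\,t^{-4\delta}Y_t\big)\le Cx^{-\beta}.$$

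*Proof.* Define $\sigma_*$ by $e^{2a\sigma_*}=t$. Outside an event of probability $Cx^{-\beta}$, for all $\sigma\ge0$,
$$\cosh J_\sigma\le xe^{a|\sigma-\sigma_*|/2},\qquad\psi(J_\sigma)\exp\Big(\frac{q^2\sigma}2-\frac{q(q+1)}2\int_0^\sigma\operatorname{sech}^2J\Big)\le x.$$
The first bound follows from (6) and a union bound over unit intervals. The second is the maximal inequality for a positive local martingale, by (5).

Let σ correspond to $v=t$. By (3), $\sigma\le\sigma_*+C$. If $\sigma\le\sigma_*$, then (12) gives $t\le a^{-1}x^2e^{a\sigma_*}e^{a\sigma}$. In either case $e^{a|\sigma-\sigma_*|}\le Cx^2$. Hence
$$\varrho(Z_t/\sqrt t)=e^{a(\sigma_*-\sigma)}+e^{a(\sigma-\sigma_*)}\cosh^2J_\sigma\le Cx^4.$$
By (9),
$$Z_t'/Y_t=\exp\Big(-2a\int_0^\sigma\operatorname{sech}^2J\Big)\le x^Ce^{-2aq\sigma/(q+1)}\le Cx^Ct^{-4\delta}.$$
Replace $x$ by a small power of $x$ to conclude. ∎

The next bound is uniform up to the real line. This uniformity gives the sharp condition in Theorem B.

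**Lemma 3.** *For all $z\in\mathbb H$ and $t>0$, $\mathbf Eu_t(z)\le Cb(t)$.*

*Proof.* For κ > 8, we have $1/H\le1=b(t)$. Let κ < 8. Then $r=1$ and $1/H(z)\le|z|^{d-2}$, with $0<2-d<1$. By scaling, it suffices to bound $\mathbf Eu_1(z)$.

If $a\le1$, Tanaka's formula and (10) give $|X_1|\ge\widetilde W_1-\min_{[0,1]}\widetilde W$ for a Brownian motion $\widetilde W$. The right side has the law of $|W_1|$, so $\mathbf E_z^*|X_1|^{d-2}\le C$.

Now let $a>1$. Choose $j_0\ge1$ such that $6a^2\operatorname{sech}^4j\le e^{-j}/2$ for $j\ge j_0$. Let $\mathcal C$ be the cone $\{|x|\le y\sinh j_0\}$. For $z\in\mathcal C$, (8) and (K1) give
$$cy^2\,\mathbf Eu_t(z)\le\mathbf E[\Theta_{t+y^2}-\Theta_t]\le Cy^2b(t+y^2).$$
Thus $\mathbf Eu_t(z)\le Cb(t+|z|^2)$ for $z\in\mathcal C$. The same inequality holds for all $z$ when $t=0$.

By symmetry it remains to consider $z\notin\mathcal C$ with $x>0$. Let τ be the minimum of 1 and the hitting time of $\mathcal C$. The strong Markov property gives
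$$\mathbf Eu_1(z)\le C\,\mathbf E_z^*(1-\tau+|Z_\tau|^2)^{(d-2)/2}.$$
Since $2-d<1$, it suffices to prove $\mathbf P_z^*(A_\epsilon)\le C\epsilon$ for $\epsilon\le1/2$, where $A_\epsilon=\{1-\tau+|Z_\tau|^2\le\epsilon^2\}$.

Before τ, the drift of $X$ is $(1-a)/X+\vartheta$, where $\vartheta=(a-1)Y^2/(X|Z|^2)$ is bounded by $C/y$. Put $M=\int_0^\tau\vartheta\,dW$ and $\mathcal E=\exp(-M-\frac12\langle M\rangle)$. With integrals taken up to the time corresponding to τ,
$$3\langle M\rangle\le6a^2\int\operatorname{sech}^4J\,d\sigma\le\tfrac12\int e^{-J}d\sigma.$$
By (5), $\chi(J)\exp(\frac12\int e^{-J}d\sigma)$ is a supermartingale up to that time, and $1/2\le\chi(J)\le1$. Hence $\mathbf E_z^*e^{3\langle M\rangle}\le2$. By Cauchy–Schwarz,
$$\mathbf E_z^*\mathcal E^{-1}\le\big(\mathbf E_z^*e^{2M-2\langle M\rangle}\big)^{1/2}\big(\mathbf E_z^*e^{3\langle M\rangle}\big)^{1/2}\le\sqrt2 .$$

Under $\mathbf Q=\mathcal E\cdot\mathbf P_z^*$, the process $X$ is, up to τ, a Bessel process with drift $(1-a)/X$. Continue it as such until its hitting time $\tau_0$ of zero. Classically, $\tau_0$ has the law of $x^2/(2\zeta)$, where ζ is a Gamma variable of shape $a-\frac12$. Thus $\log\tau_0$ has a density bounded uniformly in $x$.

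On $A_\epsilon$, Bessel scaling gives conditional probability at least $c$ to the event $\tau_0\le\tau+\epsilon^2$. Therefore
$$\mathbf Q(A_\epsilon)\le C\,\mathbf Q(|\tau_0-1|\le\epsilon^2)\le C\epsilon^2.$$
Finally, $\mathbf P_z^*(A_\epsilon)\le\mathbf Q(A_\epsilon)^{1/2}(\mathbf E_z^*\mathcal E^{-1})^{1/2}\le C\epsilon$. ∎

**Lemma 4 (loss of memory).** *For $s>0$, $L\ge1$ and $z\in\mathbb H$,*
$$\mathbf E|P_Lu_s(z)-P_Lu_s(i)|\le C\varrho(z)^pL^{-\beta}b(s).$$

*Proof.* Fix a small $\eta\in(0,1/32)$. By Lemma 3, we may assume that $L$ is large and $\varrho(z)\le L^\eta$. Then $y\le L^\eta$ and $|z|/y\le L^\eta$.

We couple solutions $Z,\widehat Z$ of (10) started from $i,z$, independently of $U$, through the processes $J,\widehat J$ in (12). Put $\sigma_1=\eta a^{-1}\log L$ and $\sigma_2=(16a)^{-1}\log L$. Both processes have started by time $\sigma_1$. Run them independently until the first time after $\sigma_1$ at which $|J|=|\widehat J|$. Then keep $\widehat J=\pm J$ until they reach zero, and keep them equal afterwards. This is a valid coupling because $\mathcal A$ is invariant under reflection.

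They merge no later than the first zero after $\sigma_1$ of the process with the larger modulus at $\sigma_1$. By (6) and (7), they fail to merge by $\sigma_2$ with probability at most $CL^{q\eta}e^{-c(\sigma_2-\sigma_1)}$. This is at most $CL^{-\beta}$ if η is small.

By (6), outside another event of probability $CL^{-\beta}$, both $\cosh J$ and $\cosh\widehat J$ stay below $L^{1/16}$ until $\sigma_2$. Both clocks in (12) are then at most $L^{1/4}/(2a)$ at time $\sigma_2$. Consequently,
$$\widehat Z_L=Z_{L+v}\quad\text{for some }|v|\le L^{1/3}.$$

The drift of $Z$ is bounded, because $Y\ge1$. By the Brownian maximal inequality and Lemma 2, outside a further event of probability $CL^{-\beta}$,
$$\sup_{|v|\le L^{1/3}}|Z_{L+v}-Z_L|\le CL^{1/3},\qquad Y_L\ge L^{2/5}.$$
Then (K2) and $|\nabla\log H|\le C/y$ give
$$|u_s(\widehat Z_L)-u_s(Z_L)|\le CL^{-1/15}u_s(Z_L).$$
On the exceptional events, bound the difference by $u_s(\widehat Z_L)+u_s(Z_L)$. Integrating first over $U$ and using Lemma 3 proves the claim. ∎

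## 4. Uniform integrability in a time window

For $T\ge1$, define the $\mathcal F_{T+3}$-measurable variables
$$\Delta_T=\sup\{|f_t(iy)-f_T(i)|:T+1\le t\le T+3,\ 0\le y\le1\},$$
$$V_T=\Delta_T^d+\Theta([T,T+3]).$$
For $1\le\ell\le T/2$, write $Z=f_{T-\ell,T}(i)$ and $Z'=|f'_{T-\ell,T}(i)|$, and set
$$A_{T,\ell}=\{\varrho(Z)>\ell\ \text{ or }\ Z'>\ell^{-2\delta}\operatorname{Im}Z\}.$$

**Lemma 5.** *We have $\mathbf EV_T\le Cb(T)$. Moreover, for $M\ge1$,*
$$\mathbf E[V_T;V_T>MD_T]\le CM^{-\beta}b(T),\tag{13}$$
$$\mathbf E[V_T;A_{T,\ell}]\le C\ell^{-\beta}b(T),\tag{14}$$
$$\mathbf E[V_T;V_T>T^{d/2-\delta}]\le CT^{-\beta}b(T).\tag{15}$$

*Proof.* We first show that for every $\rho\ge2$,
$$V_T\le\rho^C\Omega D_T+\mathcal R_\rho,\qquad\mathbf E\Omega^2\le C,\qquad\mathbf E\mathcal R_\rho\le C\rho^{-\beta}b(T),\tag{16}$$
where $\Omega,\mathcal R_\rho\ge0$ and Ω is independent of $\mathcal F_T$.

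Let $\mathcal T_n=(T+4^{-n}\mathbb Z)\cap[T+1,T+3]$, and put
$$\omega_{n,t}=\omega(t,4^{-n}),\qquad\xi_{n,t}=2^{-n}|f_t'(i2^{-n})|.$$
Note that $\xi_{n,t}^d=4^{-n}u_t(i2^{-n})$.

Given $t\in[T+1,T+3]$, let $t_n$ be the largest point of $\mathcal T_n$ not exceeding $t$. Move from $f_T(i)$ to $f_{t_0}(i)$ in unit time steps, and then to $f_t(iy)$ through the points $f_{t_n}(i2^{-n})$ with $2^{-n}\ge y$. By (4),
$$\Delta_T\le\omega(T,1)^C|f_T'(i)|+3\sum_{n\ge0}\max_{t\in\mathcal T_n}\omega_{n,t}^C\xi_{n,t}.\tag{17}$$

Let $x_n=\rho2^{\epsilon n}$, with $\epsilon>0$ to be chosen. Call $(n,t)$ *good* if
$$\varrho(f_{T,t}(i2^{-n}))\le x_n\quad\text{and}\quad2^{-n}|f_{T,t}'(i2^{-n})|\le x_n4^{-4\delta n}.$$
Apply Lemma 2 at time $4^n(t-T)\in[4^n,3\cdot4^n]$ and rescale. Together with (3), (11) and Lemma 3, this gives
$$\mathbf E[\xi_{n,t}^d;(n,t)\text{ not good}]\le C4^{-n}x_n^{-\beta}b(T).$$
The variable $\omega_{n,t}$ is independent of $\mathcal F_t$, and $|\mathcal T_n|\le3\cdot4^n$. So the pairs that are not good contribute to (17) a term whose $L^d$ norm is at most
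$$C\sum_n\big(x_n^{-\beta}b(T)\big)^{1/d}\le C\big(\rho^{-\beta}b(T)\big)^{1/d}.$$

For a good pair, (K1) gives
$$\xi_{n,t}\le x_n^C4^{-4\delta n}|f_T'(i)|\le\rho^C2^{-\delta n}|f_T'(i)|,$$
provided ε is small enough, depending only on κ. The variable
$$\omega(T,1)^C+3\sum_n2^{-\delta n}\max_{t\in\mathcal T_n}\omega_{n,t}^C$$
is independent of $\mathcal F_T$ and has all moments, by the Gaussian tails. This proves (16) for the term $\Delta_T^d$.

For the other term, (N2) and (K1) give
$$\Theta([T,T+3])\le\rho^CD_T\,\mu_3^T(\mathbb H)+\int_{\varrho>\rho}|f_T'|^d\,d\mu_3^T.$$
The variable $\mu^T_3(\mathbb H)$ is independent of $\mathcal F_T$ and square integrable by (N4). By (N3) and Lemmas 1 and 3, the last integral has mean at most $C\rho^{-p}b(T)$. This proves (16), and hence $\mathbf EV_T\le Cb(T)$.

On $\{V_T>MD_T\}$, we have
$$V_T\le2(V_T-MD_T/2)\le2D_T(\rho^C\Omega-M/2)_++2\mathcal R_\rho.$$
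The right side has mean at most $Cb(T)(\rho^{2C}/M+\rho^{-\beta})$. Taking ρ to be twice a small power of $M$ proves (13).

Lemma 2 with $x=\ell^{2\delta}\le\sqrt\ell$, together with (11) and Lemma 3, gives $\mathbf E[D_T;A_{T,\ell}]\le C\ell^{-\beta}b(T)$. By (13),
$$\mathbf E[V_T;A_{T,\ell}]\le M\,\mathbf E[D_T;A_{T,\ell}]+CM^{-\beta}b(T).$$
Taking $M$ to be a small power of ℓ proves (14).

For (15), assume $T\ge2$ and take $\ell=T/2$. Outside $A_{T,\ell}$, the Schwarz–Pick lemma gives
$$\frac{|f_T'(i)|}{\operatorname{Im}f_T(i)}\le \frac{Z'}{\operatorname{Im}Z}\le\ell^{-2\delta}.$$
So $D_T\le CT^{d/2-2\delta}$ by (3). Now apply (14), and (13) with $M$ of order $T^\delta$. ∎

## 5. The conditional means are nearly proportional

In this section and the next, Φ is a size functional normalized so that $\operatorname{Lip}(\Phi)\le1$. Then $\Phi(\Gamma)\le\|\Gamma-w\|_\infty$ for every $w\in\mathbb C$.

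Say that $I$ *belongs to* $T$ if $I\subset[T+1,T+3]$ and $1/2<|I|\le1$. For $t\in I$, (K3) gives $|f_t'(i)|\le4|f_t(0)-f_t(i)|\le8\Delta_T$. Hence, by (K1),
$$\|\Gamma_I-f_T(i)\|_\infty\le R^C\Delta_T,\qquad F_I\le R^CV_T.\tag{18}$$

**Proposition 6.** *The limit (2) exists, and $c_\Phi\le R^C$. For $4\le\Lambda\le T/2$, there is a random variable $B_{T,\Lambda}$ with $\mathbf EB_{T,\Lambda}\le R^C\Lambda^{-\beta}b(T)$ such that, for every $I$ belonging to $T$,*
$$\big|\mathbf E[F_I-c_\Phi\Theta(I)\mid\mathcal F_{T-\Lambda}]\big|\le B_{T,\Lambda}\quad\text{a.s.}$$

It will matter that $B_{T,\Lambda}$ does not depend on $I$.

*Proof.* Let $1\le\ell\le\Lambda/2$, to be chosen, and put $s=T-\ell$ and $\epsilon=\ell^{-\delta}$. Define $\widetilde\Gamma_I,\widetilde F_I,\widetilde\Delta$ like $\Gamma_I,F_I,\Delta_T$, with $f_{s,t}$ in place of $f_t$. Thus $\Gamma_I=f_s\circ\widetilde\Gamma_I$. With $Z=f_{s,T}(i)$, the proof of (18) gives $\|\widetilde\Gamma_I-Z\|_\infty\le R^C\widetilde\Delta$.

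**Step 1: linearization.** Let
$$E=A_{T,\ell}^c\cap\{\widetilde\Delta\le\epsilon\operatorname{Im}Z\}.$$
On $A_{T,\ell}^c\setminus E$, (K3) gives
$$\Delta_T\ge\tfrac14\epsilon\,|f_s'(Z)|\operatorname{Im}Z\ge(4\epsilon)^{-1}|f_T'(i)|.$$
Therefore (13) and (14) imply $\mathbf E[V_T;E^c]\le C\ell^{-\beta}b(T)$.

On $E$, (K3) gives $|f_s'(Z)|\widetilde\Delta\le4\Delta_T$. We claim that on $E$,
$$\|\Gamma_I-f_s(Z)-f_s'(Z)(\widetilde\Gamma_I-Z)\|_\infty\le R^C\epsilon\Delta_T.$$
Indeed, the range of $\widetilde\Gamma_I$ lies within $R^{C_1}\epsilon\operatorname{Im}Z$ of $Z$, for some constant $C_1$. If $R^{C_1}\epsilon\le1/2$, the claim follows from (K2). Otherwise it follows from (18) and the triangle inequality.

Put $F_I^\circ=|f_s'(Z)|^d\widetilde F_I\mathbf 1_E$. The defining properties of Φ now give
$$|F_I-F_I^\circ|\le R^CV_T(\epsilon+\mathbf 1_{E^c}).\tag{19}$$
The right side does not depend on $I$, and has mean at most $R^C\ell^{-\beta}b(T)$.

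**Step 2: loss of memory.** The variables $Z,\widetilde F_I,\mathbf 1_E$ are jointly independent of $\mathcal F_s$. For $I=[t,t+h]$, define the deterministic measures
$$\nu_I(\cdot)=\mathbf E[H(Z)\widetilde F_I\mathbf 1_E;Z\in\cdot\,],\qquad\lambda_I=(\phi_{t+h-s}-\phi_{t-s})\,m.$$
Then, using (8),
$$\mathbf E[F_I^\circ\mid\mathcal F_s]=\int u_s\,d\nu_I,\qquad\mathbf E[\Theta(I)\mid\mathcal F_s]=\int u_s\,d\lambda_I.$$
By the definition of $E$ and Lemma 1,
$$\nu_I\le(R\ell)^C\,\mathbf P(Z\in\cdot\,,\varrho(Z)\le\ell),\qquad\lambda_I\le\phi_{\ell+3}m,\qquad\lambda_I(\mathbb H)=\mathfrak ch.$$

Set $c_I=\nu_I(\mathbb H)/(\mathfrak ch)\le(R\ell)^C$. The signed measure $\nu_I-c_I\lambda_I$ has total mass zero. Its variation is dominated by a measure $\lambda_*$ that does not depend on $I$ and, by Lemma 1, satisfies $\int\varrho^p\,d\lambda_*\le(R\ell)^C$. With $L=\Lambda-\ell\ge\Lambda/2$, (11) gives
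$$\big|\mathbf E[F_I^\circ-c_I\Theta(I)\mid\mathcal F_{T-\Lambda}]\big|\le\int|P_Lu_{T-\Lambda}(z)-P_Lu_{T-\Lambda}(i)|\,\lambda_*(dz).$$
By Lemma 4, the right side has mean at most $(R\ell)^C\Lambda^{-\beta}b(T)$.

Choose $\ell=\Lambda^\eta$ with $\eta=\eta(\kappa)\in(0,1/2]$ small. Combining with (19), we obtain a variable $B'$, not depending on $I$, such that
$$\big|\mathbf E[F_I-c_I\Theta(I)\mid\mathcal F_{T-\Lambda}]\big|\le B',\qquad\mathbf EB'\le R^C\Lambda^{-\beta}b(T).\tag{20}$$

**Step 3: the constant.** Let $e(t)$ be the ratio in (2). By scaling, $\mathbf EF_I/\mathbf E\Theta(I)=e(t/h)$. Since $\mathbf E\Theta(I)\ge cb(T)$, (18) and (20) give
$$e(t/h)\le R^C,\qquad|e(t/h)-c_I|\le R^C\Lambda^{-\beta}.$$
For fixed Φ, the number $c_I$ depends only on Λ and the translated interval $I-T$. Translate $I$ and $T$ together to infinity, keeping Λ fixed. It follows that every limit point of $e$ at infinity is within $R^C\Lambda^{-\beta}$ of $c_I$.

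Since Λ is arbitrary, the limit $c_\Phi$ exists, and $|c_\Phi-c_I|\le R^C\Lambda^{-\beta}$. Take
$$B_{T,\Lambda}=B'+R^C\Lambda^{-\beta}\,\mathbf E[V_T\mid\mathcal F_{T-\Lambda}].\qquad∎$$

## 6. Proof of Theorem C

Put $X_I=F_I-c_\Phi\Theta(I)$. We first treat intervals of comparable lengths.

**Lemma 7.** *For each $n\ge0$, with $N=2^n$, there is a random variable $\Xi_n\ge0$ with $\mathbf E\Xi_n\le CN^{-\beta}$ such that the following holds. For every deterministic family $\mathcal I$ of non-overlapping subintervals of $[0,1]$ with lengths in $(\frac1{2N},\frac1N]$,*
$$\sup_t\Big|\sum_{I\in\mathcal I,\ I\subset[0,t]}X_I\Big|+\max_{I\in\mathcal I}\Theta(I)\le R^C(\Xi_n+M_{\mathcal I}),$$
*where $M_{\mathcal I}\ge0$ satisfies*
$$\mathbf EM_{\mathcal I}\le CN^{-\beta},\qquad\mathbf P(M_{\mathcal I}>8N^{-\delta/8},\ \Xi_n\le1)\le C\exp(-N^{\delta/8}).$$

*Proof.* Pass to the chain driven by $\sqrt N\,U_{t/N}$. The intervals now lie in $[0,N]$ and have lengths in $(1/2,1]$. Both $X_I$ and $\Theta(I)$ are multiplied by $N^{d/2}$.

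Assign $I$ to the integer $T\ge1$ if its left endpoint lies in $[T+1,T+2)$. Then $I$ belongs to $T$, and each $T$ receives at most two intervals. Assign the remaining intervals, at most four, to $T=0$, and put $V_0=(1+\sup_{[0,3]}|U|)^d+\Theta_3$. By (3), (18) and Proposition 6, there is $A=R^C$ such that
$$|X_I|\le AV_T,\qquad\mathbf EB_{T,\Lambda}\le A\Lambda^{-\beta}b(T).$$

For bounded $n$, we may take $\Xi_n=\sum_{T\le N}V_T$ and $M_{\mathcal I}=0$. So assume that $\Lambda=\lfloor N^{\delta/8}\rfloor$ satisfies $4\le\Lambda\le\sqrt N/2$.

For $\sqrt N\le T\le N$, write $\mathbf E_T=\mathbf E[\,\cdot\mid\mathcal F_{T-\Lambda}]$, and define
$$G_T=\{V_T\le N^{d/2-\delta}\},\qquad V_T'=V_T\mathbf 1_{G_T^c},\qquad \overline X_I=X_I\mathbf 1_{G_T}-\mathbf E_T[X_I\mathbf 1_{G_T}].$$
Then
$$|X_I-\overline X_I|\le AV_T'+A\,\mathbf E_TV_T'+B_{T,\Lambda}.$$
With $\sum'$ denoting the sum over $\sqrt N\le T\le N$, set $Q=N^{-d/2}\sum'\mathbf E_TV_T$ and
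$$\Xi_n=N^{-\delta}+N^{-\delta/4}Q+N^{-d/2}\Big(\sum_{0\le T<\sqrt N}V_T+{\sum}'\big(V_T'+\mathbf E_TV_T'+A^{-1}B_{T,\Lambda}\big)\Big).$$
This variable does not depend on $\mathcal I$. Since $\sum_{1\le T\le x}b(T)\le Cx^{d/2}$, Lemma 5 gives $\mathbf EQ\le C$ and $\mathbf E\Xi_n\le CN^{-\beta}$.

The quantity $4AN^{d/2}\Xi_n$ bounds $\max\Theta(I)$, the total contribution of the intervals with $T<\sqrt N$, and $\sum|X_I-\overline X_I|$. It remains to bound the partial sums of the $\overline X_I$.

Split these intervals into at most $2(\Lambda+3)\le8N^{\delta/8}$ classes, according to $T$ modulo $\Lambda+3$ and whether $I$ is the first or second interval assigned to $T$. The variable $\overline X_I$ is $\mathcal F_{T+3}$-measurable and has mean zero given $\mathcal F_{T-\Lambda}$. So within each class, the partial sums of $\overline X_I/(AN^{d/2})$ form a martingale. Its increments are bounded by $2N^{-\delta}$, and its predictable quadratic variation is at most $N^{-\delta}Q$.

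Let $M^*$ be the maximum modulus of this martingale. Doob's inequality gives $\mathbf EM^*\le CN^{-\delta/2}$. On $\{\Xi_n\le1\}$ we have $Q\le N^{\delta/4}$, so Freedman's inequality [F] gives
$$\mathbf P(M^*>N^{-\delta/4},\ \Xi_n\le1)\le2\exp\Big(-\frac{N^{-\delta/2}}{2(N^{-3\delta/4}+2N^{-5\delta/4})}\Big)\le2e^{-N^{\delta/4}/6}.$$
Take $M_{\mathcal I}$ to be the sum of $M^*$ over the classes. ∎

Now let π be any partition, and let $\pi(n)$ be the family of its intervals with lengths in $(2^{-n-1},2^{-n}]$. Since
$$0\le\Theta_t-\sum_{I\in\pi,\ I\subset[0,t]}\Theta(I)\le\max_{I\in\pi}\Theta(I),$$
Lemma 7 gives
$$\sup_{t\le1}\Big|\sum_{I\in\pi,\ I\subset[0,t]}F_I-c_\Phi\Theta_t\Big|\le R^C\sum_{n:\,2^{-n}<2|\pi|}(\Xi_n+M_{\pi(n)}).\tag{21}$$
Taking expectations proves the $L^1$ bound for small α.

By Markov's inequality and Borel–Cantelli, almost surely $\Xi_n\le2^{-\beta n/2}$ for all large $n$. Take $\alpha\le\min(\beta/2,\delta/32)$, and suppose $|\pi_k|\le(\log k)^{-1/\alpha}$ for large $k$. Then
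$$\sum_k\ \sum_{n:\,2^{-n}<2|\pi_k|}\exp(-2^{n\delta/8})\le C\sum_k\exp(-|\pi_k|^{-2\alpha})<\infty.$$
So almost surely, for all large $k$, every $n$ occurring in (21) satisfies $M_{\pi_k(n)}\le8\cdot2^{-n\delta/8}$. Thus (21) is $O(|\pi_k|^\alpha)$. ∎

## 7. Proofs of Theorems A and B

Lemma 4 with $s=L=t/2$ gives $|\mathbf Eu_t(z)-\mathbf ED_t|\le C\varrho(z)^pt^{-\beta}b(t)$ for $t\ge2$. Insert this into (8) and use Lemma 1. For each $z\in\mathbb H$, we obtain
$$\lim_{t\to\infty}\frac{\mathbf Eu_t(z)}{\mathbf E\Theta([t,t+1])}=\frac1{\mathfrak c}.\tag{22}$$

**Proof of Theorem A.** Apply Theorem C to $\Phi(\Gamma)=|\Gamma(1,0)-\Gamma(0,0)|$. It remains to show that $c_\Phi>0$.

The point $w=f_{t,t+1}(0)$ is independent of $\mathcal F_t$ and has the law of $\gamma(1)$. It lies in $\mathbb H$ with positive probability, since otherwise scaling and continuity would force $\gamma\subset\mathbb R$. On that event, (K3) and (K1) give
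$$|\gamma(t+1)-\gamma(t)|=|f_t(w)-f_t(0)|\ge\varrho(w)^{-C}|f_t'(i)|.$$
Thus $\mathbf EF_{[t,t+1]}\ge c\,\mathbf ED_t$, and (22) gives $c_\Phi>0$. ∎

**Proof of Theorem B.** For $z\in\mathbb H$, let
$$\Phi_z(\Gamma)=\Big|\frac1{2\pi i}\oint_{|\zeta-z|=y/2}\frac{\Gamma(1,\zeta)}{(\zeta-z)^2}\,d\zeta\Big|.$$
This is a size functional with $R=5\varrho(z)$ and $\operatorname{Lip}(\Phi_z)\le2\varrho(z)$. By Cauchy's formula, its sums are $S^{\pi,\delta_z}$. By (22) and $b(t+1)/b(t)\to1$, its constant is $H(z)/\mathfrak c$.

Lemma 3 also gives
$$\mathbf ES_1^{\pi,\delta_z}=H(z)\sum_jh_j\,\mathbf Eu_{t_j}(\sqrt{h_j}\,z)\le CH(z)\int_0^1b(t)\,dt .$$
Combine this with Theorem C and $H\ge1/\varrho$ to get
$$\mathbf E\sup_{t\le1}\big|S_t^{\pi,\delta_z}-\mathfrak c^{-1}H(z)\Theta_t\big|\le CH(z)\min\big(1,\varrho(z)^C|\pi|^\alpha\big).$$

Integrate against ν. Dominated convergence gives part 1. The inequality $\min(1,x)\le x^\eta$, for small $\eta>0$, gives the polynomial rate in part 2. Borel–Cantelli then gives the dyadic statement. If ν has compact support, $(\int\Phi_z^d\,\nu(dz))^{1/d}$ is itself a size functional, and Theorem C applies directly.

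For part 3, apply part 1 to the restrictions of ν to increasing compact sets, and use $\Theta_t>0$. ∎

**The localized formula of [LS].** The measure used in [LS] is $\nu=\phi_1G\,dA$. For it, $\int H\,d\nu=\mathfrak c$ by Lemma 1, so the limit in Theorem B is exactly Θ.

Their almost sure formula in a domain $D$ also holds for every κ < 8. Put $N=2^n$ and $\xi_j=(\mu_{j/N}-\mu_{(j-1)/N})(D)$. By (N2) and (N3), their summands are $\mathbf E[\xi_j\mid\mathcal F_{(j-1)/N}]$. Scaling and (15) give
$$\sum_{j\le N}\mathbf E[\xi_j;\xi_j>N^{-\delta}]\le CN^{-\beta}.$$
The compensated sums of $\xi_j\mathbf 1_{\{\xi_j\le N^{-\delta}\}}$ form a martingale of variance at most $N^{-\delta}\mathbf E\Theta_1$. Doob's inequality, Borel–Cantelli and the continuity of Θ give almost sure convergence of their sums to $\mu_t(D)$, uniformly in $t\le1$.

## 8. Proof of Proposition D

For κ = 8, we have $d=2$, $r=1$, $q=0$ and $1/H=\sin\theta$. Formulas (9)–(12) remain valid, and $J$ is now a Brownian motion. Writing $\theta_t=\arg Z_t$,
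$$\mathbf E|f_t'(iy)|^2=\mathbf E_{iy}^*\sin\theta_t\le1.\tag{23}$$

Under $\mathbf P_i^*$, the ratio $Y_n^2/n$ is bounded, by (3). It also tends to zero in probability. Indeed, define σ by $e^{2a\sigma}=\epsilon n$. For large $n$, (12) shows that $Y_n^2\ge\epsilon n$ forces
$$\int_{\sigma-1}^\sigma\cosh^2J\le e^{2a}/\epsilon.$$
For Brownian motion, the probability of this event tends to zero as $\sigma\to\infty$.

Since $\partial_tY_t^2=2a\sin^2\theta_t$, Cauchy–Schwarz gives
$$\frac1n\int_0^n\mathbf ED_t\,dt\le\Big(\frac{\mathbf E_i^*Y_n^2}{2an}\Big)^{1/2}\to0.$$
By (3), (9) and (K1), $D_{k+v}\ge\omega(k,1)^{-C}D_k$ for $0\le v\le1$. Independence gives $\mathbf ED_k\le C\,\mathbf ED_{k+v}$. Hence $\frac1n\sum_{k<n}\mathbf ED_k\to0$.

Fix $\eta\in(0,1)$. By (23) and Minkowski's integral inequality, $\|\gamma(k)-f_k(i\eta)\|_{L^2}\le\eta$. By (3) and (K1),
$$|f_{k+1}(i\eta)-f_k(i\eta)|\le C_\eta\,\omega(k,1)^C|f_k'(i)|.$$
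Therefore, by scaling,
$$\mathbf E\sum_{k<n}\big|\gamma(\tfrac{k+1}n)-\gamma(\tfrac kn)\big|^2=\frac1n\sum_{k<n}\mathbf E|\gamma(k+1)-\gamma(k)|^2\le8\eta^2+\frac{C_\eta}n\sum_{k<n}\mathbf ED_k.$$
Let $n\to\infty$, and then $\eta\to0$. ∎

## References

- [F] D. Freedman, On tail probabilities for martingales, *Ann. Probab.* 3 (1975).
- [FT] P. Friz and H. Tran, On the regularity of SLE trace, arXiv:1611.01107.
- [HY] N. Holden and Y. Yuan, Regularity of the Schramm–Loewner evolution: up-to-constant variation and modulus of continuity, arXiv:2211.15609.
- [K] T. Kennedy, The length of an SLE – Monte Carlo studies, *J. Stat. Phys.* 128 (2007).
- [L] G. Lawler, Dimension and natural parametrization for SLE curves, arXiv:0712.3263.
- [LR1] G. Lawler and M. Rezaei, Basic properties of the natural parametrization for the Schramm–Loewner evolution, arXiv:1203.3259.
- [LR2] G. Lawler and M. Rezaei, Minkowski content and natural parameterization for the Schramm–Loewner evolution, *Ann. Probab.* 43 (2015).
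- [LS] G. Lawler and S. Sheffield, A natural parametrization for the Schramm–Loewner evolution, *Ann. Probab.* 39 (2011); arXiv:0906.3804.
- [LSW] G. Lawler, O. Schramm and W. Werner, Conformal invariance of planar loop-erased random walks and uniform spanning trees, *Ann. Probab.* 32 (2004).
- [LZ] G. Lawler and W. Zhou, SLE curves and natural parametrization, *Ann. Probab.* 41 (2013).
- [M] D. McLeish, A maximal inequality and dependent strong laws, *Ann. Probab.* 3 (1975).
- [O] OpenAI, An explicit exact Hausdorff gauge for SLE, preprint, 2026.
- [RS] S. Rohde and O. Schramm, Basic properties of SLE, *Ann. of Math.* 161 (2005).
- [RZ] M. Rezaei and D. Zhan, Higher moments of the natural parameterization for SLE curves, arXiv:1412.3700.
- [Z1] D. Zhan, An exact Hausdorff measure as natural length for SLE, arXiv:2610.15066.
- [Z2] D. Zhan, Exponential integrability of SLE Minkowski content, arXiv:2611.34878.
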